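# Preemption under Precedence Constraints: Liu's Conjecture for Many Machines

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how much preemption helps in scheduling precedence-constrained jobs. There are $m$ identical machines and a partially ordered set of jobs of arbitrary lengths, and the goal is to minimize the makespan. A conjecture going back to Liu (1972) states that the best nonpreemptive schedule is at most $\frac{2m}{m+1}$ times as long as the best preemptive one. Coffman and Garey proved this for $m=2$. For $m\ge3$ the best general bound has been Graham's $2-\frac1m$.

We prove the conjecture for all sufficiently large $m$, and the bound is tight. We show that a counterexample would consist almost entirely of short time intervals, each occupied by exactly $m+1$ nearly identical jobs. We then show that a minimal counterexample can be cut at such intervals without loss.

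## 1 Introduction

Scheduling partially ordered jobs on identical machines is one of the oldest problems in scheduling theory. In a *nonpreemptive* schedule, a job that has started runs to completion. In a *preemptive* schedule, it may be interrupted and resumed later, possibly on another machine. Interruptions are costly in many systems and impossible in others, which raises a basic question:

> *By what factor can the optimal makespan grow when preemption is forbidden?*

This factor is called the *power of preemption*. Graham's analysis of list scheduling [4] uses only the total work and the longest chain, so it bounds the factor by $2-\frac1m$. On the other hand, $m+1$ independent unit jobs show that the factor is at least $\frac{2m}{m+1}=2-\frac2{m+1}$. *Liu's conjecture*, which originates in [7], asserts that this example is the worst one for every precedence order.

The conjecture is known for two machines [2], and for unit-length jobs and for tree-structured orders [5]. To our knowledge, no bound below Graham's was known for general instances for any $m\ge3$.

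### 1.1 Our Contributions and Techniques

Write $\mathrm{OPT}$ and $\mathrm{PRE}$ for the optimal nonpreemptive and preemptive makespans.

**Theorem 1 (Power of Preemption).** *There is an $m_0$ such that, for all $m\ge m_0$, all job lengths and all precedence constraints,*
$$\mathrm{OPT}\le\frac{2m}{m+1}\,\mathrm{PRE}.$$
*The factor cannot be improved.*

We do not compute $m_0$, and the conjecture remains open for the finitely many values $3\le m<m_0$.

| Setting | Upper bound | Lower bound |
|---|---|---|
| General instances, any $m$ | $2-\frac1m$ [4] | $\frac{2m}{m+1}$ |
| General instances, $m=2$ | $\frac43$ [2] | $\frac43$ |
| Unit lengths or trees, any $m$ | $\frac{2m}{m+1}$ [5] | $\frac{2m}{m+1}$ |
| General instances, $m\ge m_0$ | $\frac{2m}{m+1}$ (Theorem 1) | $\frac{2m}{m+1}$ |

*Table 1: The power of preemption under precedence constraints.*

**Technical Overview.** We argue by contradiction along a sequence of counterexamples with $m\to\infty$. The proof has three parts.

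*The sweep.* A preemptive schedule gives each job a window. We place each job as one interval in its window, ignoring capacity, and repair the result by stopping a clock whenever a job must wait. In a counterexample, every placement leads to at most $2+o(1)$ busy machines on average while the clock moves.

*Layers.* We test this restriction against several random placements. It forces almost all of the time axis to split into *layers*, each with a *crew* of exactly $m+1$ nearly identical jobs. All other jobs together cover a negligible part of the axis, wherever they are placed.

*Peeling.* Two jobs of a crew must run one after the other. Averaging over this pair shows that a layer can be scheduled within its exact share of the bound, so induction applies on both sides of it. Jobs whose windows extend far beyond the layer obstruct the cut. We move them between two nearby cuts, where they are no longer negligible. The part between the cuts therefore cannot be a counterexample.

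### 1.2 Related Work

For independent jobs, the power of preemption is $\frac{2m}{m+1}$ on identical machines (see Braun and Schmidt [1]), $2-\frac1m$ on uniform machines (see Soper and Strusevich [10]), and $4$ on unrelated machines [3]. Megow and Zondervan [8] recently determined the related power of migration for jobs with time windows.

Several of our tools have precedents. Pausing a nominal clock while running jobs continue is the device behind the insertion lemma of Jansen and Ohnesorge [6], who also place jobs randomly in enlarged windows when $m$ is large. Starting a job near a chosen point of its preemptive execution is the $\alpha$-point idea, which goes back to Phillips, Stein and Wein [9]. Observation 2 is the one-dimensional Hardy–Littlewood maximal inequality, and the set in Lemma 1 is built as in Riesz's rising sun lemma.

The only scheduling result we use without proof is Graham's bound [4]: on $k$ machines, $\mathrm{OPT}$ is at most the total work divided by $k$, plus the length of a longest chain.

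## 2 Preliminaries

We write $|X|$ for Lebesgue measure. Two intervals *overlap* if their interiors meet.

**Window Instances.** A *window instance* has a horizon $[0,P]$. Each job $j$ has a length $p_j>0$ and a window $W_j=[r_j,d_j]\subseteq[0,P]$, with *slack* $\sigma_j=d_j-r_j-p_j\ge0$. Job $i$ precedes job $j$ if and only if $d_i\le r_j$. There are two kinds of jobs.

- A *regular* job has a *reference set* $R_j\subseteq W_j$, a finite union of intervals with $|R_j|=p_j$. The *reference load* $x(\tau)=\#\{j:\tau\in R_j\}$ is at most $m$.
- A *guest* has no reference set and satisfies $\sigma_j\ge p_j$.

Let $w$ be the total length of all jobs and $A$ that of the guests. Put $u_j=\min(\sigma_j,p_j)$, and let $\Lambda$ be the sum of $u_j$ over the regular jobs.

A preemptive schedule of makespan $P$ gives a window instance without guests: let $W_j$ run from the start of $j$ to its completion. This only adds precedence constraints.

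**The Potential.** Put $\lambda=1-m^{-1/2}$ and $\alpha=\lambda/(m+1)$, and define
$$f(k)=\frac{2m}{m+1}-\alpha(m-k),\qquad \Phi=\int_0^Pf(x)+\alpha A=\frac{2m}{m+1}P-\alpha(mP-w).$$
Without guests we have $w\le mP$, so the upper bound in Theorem 1 follows from the next statement.

**Theorem 2 (Upper Bound).** *For all sufficiently large $m$, every window instance without guests satisfies $\mathrm{OPT}\le\Phi$.*

We also use the function $g$ given by $g(0)=0$, $g(1)=1$ and $g(k)=f(k)$ for $k\ge2$. It is nondecreasing, and $g\le f$.

**Observation 1 (Contraction).** *Let $D$ be a finite union of intervals on which $x\le1$ and which overlaps no guest window. Delete $D$ from the time axis, shorten the regular jobs accordingly, and drop the jobs of length zero. The resulting instance has optimum $\mathrm{OPT}'$ with $\mathrm{OPT}\le\mathrm{OPT}'+\int_Dg(x)$.*

*Proof.* Contraction preserves all precedence relations among the remaining jobs. Lengthening a job by $z$ costs at most $z$: delay all jobs that start at or after its completion. Reinserting a job of length $z$ also costs at most $z$: do the same at the completion of its last predecessor, or at time $0$. The deleted work is $\int_Dg(x)$. ∎

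**Timetables and Placements.** A *timetable* of horizon $L$ gives each job an interval $J_j=[s_j,s_j+p_j)\subseteq[0,L]$. It respects precedence but may violate capacity. Its *load* is $N(\tau)=\#\{j:\tau\in J_j\}$.

A *placement* is a timetable of horizon $P$ with $J_j\subseteq W_j$ for all $j$. The *early* and *late* intervals of $j$ are $J_j^-=[r_j,r_j+p_j)$ and $J_j^+=[d_j-p_j,d_j)$. In a placement, each regular job has $|J_j\setminus R_j|\le u_j$. Hence
$$\int(N-m)^+\le\Lambda+A.\tag{1}$$

**Observation 2 (Covering).** *Every finite family of intervals has a subfamily with the same union that splits into two families of disjoint intervals. Consequently, if $\nu$ is a measure of total mass $\|\nu\|$, any finite union of intervals $X$ with $\nu(X)>K|X|$ has measure at most $2\|\nu\|/K$.*

## 3 The Structure of Counterexamples

A *bad sequence* is a sequence of window instances with $m\to\infty$, scaled so that $P=1$, in which $A=O(1)$ and $\mathrm{OPT}>\Phi$. We fix one throughout this section.

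Asymptotic notation refers to this sequence and is uniform over the jobs and intervals under discussion. *Almost all* intervals of a family means all except some of total length $o(1)$. By Markov's inequality, nonnegative errors $e_I$ with sum $o(1)$ satisfy $e_I=o(|I|)$ for almost all $I$.

**Theorem 3 (Structure).** *The instances of a bad sequence have families of disjoint closed intervals, called layers, each with a crew of $m+1$ regular jobs, such that the following hold.*

**(a)** *The layers have total length $1-o(1)$. Each job in the crew of $I$ has $W_j\supseteq I$, and both $p_j$ and $|W_j|$ are $(1+o(1))|I|$. The union of these windows, called the hull of $I$, meets no other layer.*

**(b)** *Call a job a stray if it is in no crew. In every placement, the intervals of the strays cover a set of measure $o(1)$.*

**(c)** *For each constant $C$, almost no layer has a hull that overlaps the hull of another layer whose length is within a factor $C$ of its own.*

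### 3.1 The Sweep

The *sweep* turns a timetable into a nonpreemptive schedule. A clock runs from $0$ to $L$. Job $j$ is released when the clock reaches $s_j$, and starts as soon as a machine is free. The clock obeys three rules.

1. While a released job is waiting, the clock stands still. This is a *stall*, and all $m$ machines are busy during it.
2. Otherwise, if some job is running, the clock moves at unit speed.
3. Otherwise, it jumps to the next release, or to $L$.

When the clock shows $\tau$, a released unfinished job $j$ has at most $s_j+p_j-\tau$ work left. In particular, $\tau\in J_j$. So jobs with disjoint intervals run one after the other, and the schedule is feasible. Moreover, a stall at $\tau$ requires $N(\tau)>m$.

Let $n(\tau)$ be the number of jobs running as the clock passes $\tau$. Let $\mu_j$ be the distance the clock moves while $j$ runs. Thus $j$ finishes at clock value $s_j+\mu_j$, and $\sum_j\mu_j=\int n$. Define
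$$M=\int_0^Ln+m\,|\{n=0\}|.$$
The total stall time is $(w-\int n)/m$, so the makespan is $L+(w-M)/m$.

For a placement, this makespan exceeds $\Phi$. With $H=m-w$ and $\beta=1-m\alpha\in[m^{-1/2},2m^{-1/2}]$, this says that $M<\frac{2m}{m+1}-\beta H$. Since $M\ge0$ and $H\ge-A$, we obtain
$$w=(1+o(1))m,\qquad \mathrm{OPT}\ge2-o(1),\qquad M\le2+o(1)\ \text{ for every placement}.\tag{2}$$

The next lemma limits how much of a job can be processed during stalls.

**Lemma 1 (Shadow Lemma).** *Let $\tau_0\in[s_j+\mu_j,s_j+p_j]$, and let $q$ be the number of jobs $i$ with $s_i\le s_j+\mu_j$ and $\tau_0\in J_i$. If $q\le m$, then*
$$(m-q)(s_j+p_j-\tau_0-\mu_j)\le\int_{J_j}(N-m)^+.$$

*Proof.* Let the stalls during the execution of $j$ occur at clock values $\tau_1<\tau_2<\cdots$ and take up $z_1,z_2,\dots$ of that execution. Put $v_1=\tau_1$, $v_k=\max(\tau_k,v_{k-1}+z_{k-1})$ and $U_k=[v_k,v_k+z_k)$. The union $U$ of these intervals lies in $J_j$ and has measure $p_j-\mu_j$. By induction, $U$ contains $[\tau_k,v_k+z_k)$ for every $k$.

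We claim that each job $i$ runs for at most $|J_i\cap U|$ time during these stalls. Suppose it takes part in stalls $a,\dots,b$. If $J_i$ extends to the end of $U_b$, then it contains $U_a,\dots,U_b$, and we are done. Otherwise, let $c\ge a$ be least such that $U_c,\dots,U_b$ are contiguous. The part of $J_i$ after $\tau_c$ lies in $U$, and its length bounds the work that $i$ has left at $\tau_c$. If $c>a$, then $v_c=\tau_c$, so the part of $J_i$ before $\tau_c$ contains $U_a,\dots,U_{c-1}$. This proves the claim.

Let $N'\le N$ be the load of the jobs with $s_i\le s_j+\mu_j$. The claim gives $\int_UN'\ge m|U|$, and hence $\int_U(m-N')^+\le\int_{J_j}(N-m)^+$. From $\tau_0$ onward $N'\le q$, and $U$ has measure at least $s_j+p_j-\tau_0-\mu_j$ there. ∎

### 3.2 Finding the Layers

We first show that there is little slack in total.

**Lemma 2.** $\Lambda=O(1)$.

*Proof.* For each regular job with $u_j>0$, draw $t_j$ uniformly from the first $u_j$ units of $R_j$. Then draw $s_j$ uniformly from a subinterval of $[r_j,d_j-p_j]$ that has length $u_j$ and lies within distance $2u_j$ of $t_j$. If $\sigma_j\le p_j$, the whole range qualifies, because $t_j\le r_j+2u_j$. Otherwise a subinterval nearest to $t_j$ qualifies.

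Make these choices independently for different jobs, and place all other jobs early. For every interval $X$,
$$\sum_ju_j\Pr[t_j\in X]\le m|X|.\tag{3}$$

Let $\varepsilon=1/1000$. The jobs with $\mu_j\ge\varepsilon u_j$ contribute at most $M/\varepsilon=O(1)$ to $\Lambda$. Any other regular job $j$ spends at least $p_j/2$ in stalls. Hence one of the following groups of other jobs does at least $mp_j/8$ work while $j$ runs:

1. the guests;
2. the regular jobs $i$ with $s_i<s_j-\varepsilon u_j$;
3. the regular jobs $i$ with $|s_i-s_j|\le\varepsilon u_j$.

Let $\Lambda_1,\Lambda_2,\Lambda_3$ be the sums of $u_j$ over the jobs $j$ in the three cases.

*Case 1.* Each unit of guest work is simultaneous with at most $m$ jobs, so $\Lambda_1\le8A$.

*Case 2.* At least $m/8$ jobs are running while the clock crosses $X_j=[s_j-\varepsilon u_j,s_j]$. Thus $X_j$ lies in the set $\{n\ge m/8\}$, which has measure $O(1/m)$. Let $h=\sum_j\mathbf 1_{X_j}$, summed over all randomly placed jobs. If $u_j\le u_i$ and $X_j$ meets $X_i$, then $|t_i-t_j|\le5u_i$. So (3) gives $\mathbb E\int h^2\le\varepsilon\Lambda+20\varepsilon m\Lambda$. By Cauchy–Schwarz, $\mathbb E\Lambda_2=O(\sqrt\Lambda)$.

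*Case 3.* Here $Y_j\ge mp_j/8$, where $Y_j$ is the sum of $\min(p_i,p_j)$ over the third group. Condition on $t_j$ and on all other jobs. Then $i$ is in this group with probability at most $2\varepsilon$, and only if $|s_i-t_j|\le3u_j$. In that event, the first $\min(p_i,p_j)$ units of $J_i$ lie in $X=[t_j-3p_j,t_j+4p_j]$, so
$$\min(p_i,p_j)\le|R_i\cap X|+\min(u_i,p_j).$$
The first terms sum to at most $7mp_j$. If $0<u_i\le p_j$, then $|t_i-t_j|\le5p_j$, so by (3) these jobs contribute at most $10mp_j$ to the second terms in expectation. Therefore
$$\mathbb EY_j\le2\varepsilon p_j\Big(17m+\sum_{i:\,u_i>p_j}\Pr\big[|s_i-t_j|\le3u_i\big]\Big).$$
Apply Markov's inequality, sum over $j$ with weights $u_j$, and use (3) for each fixed $i$. This gives $\mathbb E\Lambda_3\le16\varepsilon(17+6)\Lambda\le\Lambda/2$.

Altogether $\Lambda\le O(1)+O(\sqrt\Lambda)+\Lambda/2$. ∎

A *layering* is a family of disjoint closed intervals, its *layers*, of total length $1-o(1)$, together with disjoint sets of regular jobs, the *lanes* of the layers. For some $\delta=o(1)$, a layer $I$ of length $y$ must have between $(1-\delta)m$ and $m+1$ lanes, each satisfying
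$$I\subseteq W_j,\qquad(1-\delta)y\le p_j\le|W_j|\le(1+\delta)y.$$
By (2), the jobs that are not lanes have total length $o(m)$.

**Lemma 3.** *A layering exists.*

*Proof.* Place every job early, and let $\eta=m^{-1/4}$. By (1) and Lemma 2, $\int(N-m)^+=O(1)$. Call a regular job *good* if
$$\sigma_j\le\eta p_j,\qquad\mu_j\le\eta p_j,\qquad\int_{J_j}(N-m)^+\le\eta mp_j.$$
The jobs violating one of the first two conditions have total length $O(1/\eta)$. By Observation 2, those violating the third cover a set of measure $O(1/(\eta m))$, so they too have total length $O(1/\eta)$.

For a good job $j$, obtain $J_j^\circ$ by removing $\sqrt\eta\,p_j$ from both ends of $J_j$. Apply Lemma 1 at the right end of $J_j^\circ$. It shows that at least $(1-2\sqrt\eta)m$ intervals $J_i$ contain $J_j^\circ$.

Let $N^\circ\le N$ be the load of the intervals $J_j^\circ$. Its integral is $(1-o(1))m$. So there is an $\varepsilon=o(1)$, with $\varepsilon\ge2\sqrt\eta$, such that
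$$(1-\varepsilon)m\le N^\circ(\tau)\le N(\tau)\le(1+\varepsilon)m$$
for all $\tau$ outside a set of measure $o(1)$.

For such a $\tau$, let $j$ be the longest job counted by $N^\circ(\tau)$. All but $2\varepsilon m$ of the jobs whose intervals contain $J_j^\circ$ are counted by $N^\circ(\tau)$, so they are good and no longer than $j$. Call $J_j^\circ$ a *candidate*, and choose $\lceil(1-3\varepsilon)m\rceil$ of these jobs as its lanes. Their lengths and window lengths are $(1+o(1))|J_j^\circ|$.

Select a maximal family of candidates with disjoint sets of lanes. Every candidate shares a lane with a selected one, so it lies in a $(1+o(1))$-dilate of that one. Hence the selected lengths sum to at least $1-o(1)$.

A point in $k\ge2$ selected candidates has $N-m\ge km/3$, so the overlaps have total length $O(1/m)$, counted with multiplicity. Discard each candidate of which more than an $\eta$-fraction is covered by the others. Then trim a $2\eta$-fraction from both ends of each remaining one. The resulting intervals are disjoint, and only $o(1)$ length is lost. ∎

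### 3.3 Folding the Layers

The next construction schedules every layer in two rounds that overlap slightly. Take any layering. For a layer $I$ with length $y$ and center $c$, choose a number $\gamma_I\in[0,y/100]$.

Let $\varphi$ be the left-continuous function with $\varphi(0)=0$, slope $9/5$, and a jump of $y/5-\gamma_I$ at the center of each layer $I$. We also allow extra upward jumps outside the layers, of total size $e$. The *stretched layer*, which lies between the images of the endpoints of $I$, has length $2y-\gamma_I$.

A *folded timetable* is defined as follows. Half of the lanes of each layer, rounded either way, start at the left end of the stretched layer. The other lanes finish at its right end. Every remaining job takes either its *left position*, starting at $\varphi(r_j)$, or its *right position*, finishing at $\varphi(d_j)$.

The *middle* of $I$ consists of the points at offsets $[y-\gamma_I-\delta y,\ y+\delta y)$ in the stretched layer. We call $I$ *clear* if at most $m$ intervals of the timetable meet its middle.

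**Lemma 4 (Folding Lemma).** *For every folded timetable, $\sum_{I\text{ clear}}\gamma_I\le e+o(1)$.*

*Proof.* The horizon is at most $2+e-\sum_I\gamma_I$. Apply the sweep. The jobs that are not lanes have total length $o(m)$, so the stall time during which at most $2m/3$ lanes run is $o(1)$.

During any other stall, lanes from both halves of some layer $I$ are running. So the clock is in the middle of $I$, and $I$ is not clear. Once the clock has entered this middle, the lanes of the left half finish within time $\gamma_I+2\delta y$. Hence $\mathrm{OPT}\le2+e-\sum_{I\text{ clear}}\gamma_I+o(1)$, and (2) completes the proof. ∎

The middle lies inside the jump at $c$, with a margin of $\kappa y$ on each side, where $\kappa y=y/10-\gamma_I-\delta y$. We say that job $j$ *reaches $I$*

- *from the left* if $r_j\le c$ and $p_j\ge\varphi(c)-\varphi(r_j)+\kappa y$;
- *from the right* if $d_j>c$ and $p_j\ge\varphi(d_j)-\varphi(c+)+\kappa y$.

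The left position of $j$ meets the middle only if $j$ reaches $I$ from the left. A job that reaches $I$ from the left has $J_j^-\supseteq[c,c+\kappa y)$. The mirror statements hold on the right.

Now take the layering of Lemma 3, with $e=0$ and $\gamma_I=\theta y$ for all $I$, where $3\delta\le\theta\le1/100$. A *member* of $I$ is a job that reaches it from both sides.

Every lane of $I$ is a member. Indeed, its window extends at most $\delta y$ beyond $I$. Any layer centered in this extension has half of its length there, so $\varphi(c)-\varphi(r_j)\le(0.9+3\delta)y$. The right side is symmetric.

**Lemma 5.** *One can choose $\theta=o(1)$ so that almost all layers have at least $m+1$ members.*

*Proof.* By diagonalization, it suffices to treat a fixed $\theta$. Fix also an integer $K$. Apply (1) to the all-early and all-late placements. It follows that, except for layers of total length $O(1/K)$, at most $m+K$ jobs reach a layer from each side.

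Consider such a layer with $k\le m$ members. At most $2(m-k)+2K$ jobs reach it from exactly one side. Give each job that is not a lane its left or right position by an independent fair coin. With probability at least $2^{-2K-1}$, at most $m-k$ of the one-sided jobs meet the middle, and the layer is then clear.

By Lemma 4, these layers have total length $o(1)$. Finally, let $K\to\infty$. ∎

Fix this $\theta$, so that $\kappa=1/10-o(1)$. Let $j$ be a member of $I$, and put $a=c-r_j$ and $b=d_j-c$. Then
$$p_j\ge\tfrac95a+\kappa y,\qquad p_j\ge\tfrac95b+\kappa y,\qquad p_j\le a+b.\tag{4}$$
In particular, $p_j-a\ge\frac45(p_j-b)+\kappa y$ and symmetrically, so both $p_j-a$ and $p_j-b$ are at least $5\kappa y$. The interval $I^\circ=[c-5\kappa y,c+5\kappa y]\subseteq I$ has length $(1-o(1))y$, and every member satisfies
$$I^\circ\subseteq[d_j-p_j,\ r_j+p_j],\qquad\sigma_j\le p_j/9,\qquad r_j+p_j-c\ge4p_j/9.\tag{5}$$
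Hence members are regular and have $u_j=\sigma_j$.

### 3.4 Identifying the Crews

The $m+1$ members of a layer cannot all run at once in the reference schedule, so they must have slack. We now show that using this slack already exhausts the bound $M\le2+o(1)$.

**Lemma 6.** *Let $\mathcal L$ consist of almost all layers, each with at least $m+1$ members, and let $\pi$ be any placement. There is a subfamily $\mathcal L'\subseteq\mathcal L$ of almost all layers with the following properties. Let $\mathcal M$ be the set of their members, and let $Z=\bigcup_{I\in\mathcal L'}I^\circ$.*

1. *The nonnegative quantity $\Delta=\sum_{j\in\mathcal M}|J_j^+\cap Z|-(m+1)|Z|$ is $o(1)$.*
2. *Some placement that agrees with $\pi$ outside $\mathcal M$ has $n=1$ except on a set of measure $o(1)$.*

*Proof.* Let $\bar N$ be the load obtained from $\pi$ by replacing the interval of each member of a layer in $\mathcal L$ by its whole window. As in (1), $\int(\bar N-m)^+=O(1)$.

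Choose integers $K\to\infty$ with $K^3\theta\to0$ and $K^3\le m/2$. Let $\mathcal L'$ consist of the layers $I\in\mathcal L$ such that $\int_X(\bar N-m)^+\le K|X|$ for every interval $X\supseteq I$. By Observation 2, these are almost all layers.

Let $F_j=[r_j,d_j-p_j)$. We have $|F_j|=\sigma_j\ge|W_j\cap Z|-|R_j\cap Z|$. Subtracting $|F_j\cap Z|$ and summing gives
$$\sum_{j\in\mathcal M}|F_j\setminus Z|\ \ge\ \sum_{j\in\mathcal M}|J_j^+\cap Z|-m|Z|\ =\ |Z|+\Delta.\tag{6}$$

Independently, place each job of $\mathcal M$ late with probability $1/K$, and early otherwise. All other jobs follow $\pi$. Then $N\le\bar N$.

For $I\in\mathcal L'$, take the $K^3$ members with the largest values of $d_j-p_j$, and let $t_I$ be the smallest of these values. Since the lanes are members, $t_I$ is at least the left end of $I$ minus $\delta y$. By (5), the sets $F_j$ of the members of $I$ therefore have total length $O(K^3\theta y)=o(y)$ to the right of $t_I$. With probability $1-o(1)$, at least $7K$ of these $K^3$ members are late.

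We claim that, in this event, every early member $j$ of $I$ runs until the clock reaches $\min(d_j-p_j,t_I)$. Suppose not. Then $\mu_j\le p_j/9$. Choose $\tau_0$ in the left half of $I^\circ$ with $\bar N(\tau_0)\le m+3K$. The $7K$ late members cover $\tau_0$ and start after $s_j+\mu_j$. So Lemma 1 applies with $q\le m-4K$, and (5) gives
$$4K\cdot p_j/3\le\int_{J_j}(\bar N-m)^+\le K|J_j\cup I|=(1+o(1))Kp_j,$$
a contradiction.

Since $\sum_{j\in\mathcal M}|F_j|=O(1)$, the claim and (6) show that some outcome has $\int_{[0,1]\setminus Z}n\ge|Z|+\Delta-o(1)$. Each point of $Z$ contributes at rate at least $1$ to $M$, and at rate at least $2$ if $n\ne1$ there. Thus
$$M\ge2|Z|+\Delta+|\{\tau\in Z:n(\tau)\ne1\}|-o(1).$$
As $|Z|=1-o(1)$, both assertions follow from (2). ∎

**Lemma 7.** *Almost every layer has exactly $m+1$ members, and each of them has $|W_j|=(1+o(1))y$.*

*Proof.* Apply Lemma 6 to the layers given by Lemma 5. For $j\in\mathcal M$, let $Z_j$ be the union of the sets $I^\circ$ over the layers of $\mathcal L'$ of which $j$ is a member. If $I$ has $k_I$ members, then
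$$\Delta=\sum_{I\in\mathcal L'}(k_I-m-1)|I^\circ|+\sum_{j\in\mathcal M}|(J_j^+\cap Z)\setminus Z_j|.$$
So $k_I=m+1$ for almost all $I$. Moreover, the union $B$ of $[0,1]\setminus Z$ and all the sets $(J_j^+\cap Z)\setminus Z_j$ has measure $o(1)$. By Observation 2, for almost all $I\in\mathcal L'$ the set $B$ has density $o(1)$ in every interval containing $I$.

Let $j$ be a member of such a layer. Since $J_j^+\setminus B\subseteq Z_j$, we have $|Z_j|\ge(1-o(1))p_j$. Let $y_1,\dots,y_k$ be the lengths, from left to right, of the layers of $\mathcal L'$ of which $j$ is a member. Then $\sum_iy_i\ge(1-o(1))p_j$. Since $j$ reaches the last of them from the left,
$$p_j\ge(1-o(1))(2y_1+\dots+2y_{k-1}+y_k).$$
Hence $y_1+\dots+y_{k-1}=o(p_j)$. Symmetrically, $y_2+\dots+y_k=o(p_j)$. This forces $k=1$ and $p_j=(1+o(1))y$. Now (4) gives $|W_j|=a+b=(1+o(1))y$. ∎

*Proof of Theorem 3.* **Part (a).** Keep the layers given by Lemma 7, and take their members as crews. The parts of the hulls outside their own sets $I^\circ$ have total length $o(1)$. So, for almost all $I$, the other hulls meet $I^\circ$ only in end segments of length $o(y)$. Discard the remaining layers, and trim these segments from $I^\circ$. The resulting closed intervals are the layers of the theorem. With the crews as lanes, they again form a layering.

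**Part (b).** Apply Lemma 6 to the given placement and the original layers that we kept. The new placement leaves the strays where they were. Its sweep has total stall time at most $1+o(1)$ and makespan at most $2+o(1)$.

For a layer $I$ of length $y$, let $D_I$ be the period during which the clock is between the left end of the hull and the right end of $I$. By (a), these periods are disjoint. Let $t_0,t_1\in D_I$ be the first and last times at which a job of the crew starts. Let $p=(1+o(1))y$ be the least length in the crew.

The crew has $m+1$ jobs, so $t_1\ge t_0+p$. The clock moves only $o(y)$ during $[t_0,t_1]$, so this interval contains at least $(1-o(1))y$ stall time. Summing over the layers accounts for all but $o(1)$ of the stall time. Hence almost every layer has the following properties:

- $t_1=t_0+(1+o(1))y$;
- the part of $D_I$ after $t_1$ has length $(1+o(1))y$;
- exactly one job runs during all but $o(y)$ of that part.

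Apart from $o(y)$ time, this one job is the crew job started at $t_1$.

Suppose that a stray runs at a time $t\in[t_0,t_0+p)$. No crew job has finished by then, so at least two crew jobs start after $t$. They run together for at least $t-t_0-o(y)$ time after $t_1$. Thus $t-t_0=o(y)$.

So $D_I$ contains $(2-o(1))y$ time during which no stray runs. Summing over the layers, strays run during only $o(1)$ time. Jobs with disjoint intervals run at disjoint times, and Observation 2 gives (b).

**Part (c).** By (a), only consecutive layers can have overlapping hulls. Suppose (c) fails. Along a subsequence, we can then choose disjoint pairs $(I,I')$ of consecutive layers, with overlapping hulls and lengths within a factor $C$, whose total length is $\Omega(1)$. By (b), we may assume that for none of these layers does $[c,c+y/20)$ lie in the early interval of a stray.

We fold the layering from (a). For each pair, put $\gamma_I=\gamma_{I'}=\gamma=\min(|I|,|I'|)/100$. For every other layer, put $\gamma_I=0$. In each pair, with $I$ on the left, choose $i$ in the crew of $I$ and $j$ in the crew of $I'$ with $r_j<d_i$. The point $r_j$ lies between the two layers. Add an extra jump of $3\gamma/2$ there.

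Remove $i$ and $j$ from the lanes. Give $i$ its right position, and give $j$ and all strays their left positions. No stray meets the middle of a paired layer. Job $i$ starts at offset at least $|I|+\gamma/2-\delta|I|$ in the stretched layer $I$, which is after the middle. Likewise, $j$ ends before the middle of $I'$. Neither job meets any other middle, since its window contains no other center.

So all paired layers are clear. Lemma 4 gives $2\sum\gamma\le\frac32\sum\gamma+o(1)$, with sums over the pairs. This contradicts $\sum\gamma=\Omega(1)$. ∎

Guests are strays, so (b) has the following consequence.

**Corollary 1.** *Consider window instances with $m\to\infty$ and $A=O(P)$. If some placement of the guests covers a set of measure $\Omega(P)$, then $\mathrm{OPT}\le\Phi$ for all large $m$.*

## 4 The Tight Bound

### 4.1 Peeling a Layer

The next lemma has no error term, and it is where the factor $\frac{2m}{m+1}$ arises.

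**Lemma 8 (Peeling Lemma).** *Let $m$ be large. In a window instance without guests, consider a crew of $m+1$ jobs with windows in $[a,b]$ and lengths at least $0.99y$, where $y=b-a$. Let $x_0$ be the reference load of the other jobs. Suppose that those other jobs whose windows meet $(a,b)$ have total length at most $my/100$ and contain no chain longer than $y/10$.*

*Then there are $a\le a'<b'\le b$ such that the jobs whose windows meet $(a',b')$, called the block, include the crew and have a schedule of makespan at most*
$$\int_a^bf(x)-\int_a^{a'}g(x_0)-\int_{b'}^bg(x_0).$$

*Proof.* Take distinct crew jobs $i$ and $j$, and put $a'=r_i$ and $b'=d_j$. All crew windows contain the midpoint $c$ of $[a,b]$ in their interiors. Within the block, $i$ has no predecessor and $j$ has no successor.

Run $i$ and then $j$ on one machine, starting at time $0$. Use the other $m-1$ machines for the rest of the block as follows.

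1. During $[0,y/4]$, run the jobs outside the crew whose windows start before $c$.
2. During $[y/4,5y/4]$, run the other $m-1$ crew jobs.
3. During $[5y/4,3y/2]$, run the remaining jobs.

The first and last groups fit by Graham's bound, and all precedence constraints hold. The makespan is $p_i+p_j$.

Now choose the ordered pair $(i,j)$ uniformly at random. Let $\ell=x-x_0$, and let $v(\tau)$ be the number of crew windows that do not contain $\tau$. Then
$$\mathbb E\Big[p_i+p_j+\int_a^{a'}g(x_0)+\int_{b'}^bg(x_0)\Big]=\frac1{m+1}\int_a^b\big(2\ell+v\,g(x_0)\big).$$
It suffices to show that $2\ell+v\,g(x_0)\le(m+1)f(x)$ pointwise. Put $k=x_0$ and $h=m-x$. Since $v\le m+1-\ell=k+h+1$, this follows from
$$(k+h+1)\,g(k)\le2k+(2-\lambda)h\qquad(0\le h\le m-k).$$

For $k\le1$ the inequality is immediate. For $k\ge2$ it is linear in $h$ and holds with equality at $h=m-k$, so only $h=0$ remains. The function $(k+1)f(k)-2k$ is convex and vanishes at $k=m$. At $k=2$ it tends to $-1$ as $m\to\infty$. Hence it is nonpositive on $[2,m]$. ∎

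### 4.2 Upper Bound

*Proof of Theorem 2.* Suppose the theorem fails for infinitely many $m$. For each such $m$, take a counterexample with the fewest jobs, scaled so that $P=1$. By minimality and Observation 1,
$$\text{every instance with fewer jobs and no guests has }\ \mathrm{OPT}\le\int g(x).\tag{7}$$
The counterexamples form a bad sequence, so Theorem 3 and Lemma 2 apply. From now on, $y$ denotes the length of the hull of a layer.

**Calm layers.** Let $B$ consist of the points of $[0,1]$ outside the layers, together with the early and late intervals of all strays. Then $|B|=o(1)$. Let $\nu$ be the measure that puts mass $u_j$ at both $r_j$ and $d_j$, for every job $j$. Then $\|\nu\|=O(1)$.

For a constant $K$, call a layer $I$ *calm* if it satisfies four conditions.

- **(C1)** $|B\cap X|\le|B|^{1/2}|X|$ for every interval $X\supseteq I$.
- **(C2)** $\nu(X)\le K|X|$ for every interval $X\supseteq I$.
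- **(C3)** Every hull at distance $D$ from the hull of $I$ has length at most $K(y+D)$.
- **(C4)** Every other hull that overlaps the hull of $I$ has length at most $y/K$.

The layers that are not calm have total length $O(1/K)+o(1)$. For (C1) and (C2), this is Observation 2. A layer violating (C3) lies within distance $y'/K$ of a hull of length $y'$, and outside that hull's layer. Given (C3), condition (C4) holds for almost all layers by Theorem 3(c).

Fix $K\ge10^4$ so that the calm layers have total length at least $0.9$. By Observation 2, there is a calm layer $I_1$ such that calm layers cover at least two thirds of every interval $X$ with $I_1\subseteq X\subseteq[0,1]$.

A *visitor* of a calm layer with hull $[a,b]$ is a job outside its crew whose window meets $(a,b)$. It is *right-far* if $d_j>b+y$, and *left-far* if $r_j<a-y$.

**Claim 1.** *For large $m$, every right-far visitor is a stray with $p_j\le(d_j-b)/2$, so $u_j=p_j$. The other visitors have total length at most $my/200$ and contain no chain longer than $y/20$. The mirror statements hold for left-far visitors.*

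*Proof.* A visitor from another crew has a window of length at most $y/K$, by (C4). For a stray visitor, apply (C1) to the smallest interval containing $[a,b]$ and $J_j^+$. This gives $p_j=o\big(y+(d_j-b)^+\big)$. The first assertion follows, and all other visitors have length at most $y/K$.

Among these other visitors, those with $\sigma_j\ge p_j$ have total length at most $\nu([a,b+y])\le2Ky$. The rest have windows in $[a-2y/K,b+2y/K]$. There the crew leaves only $(4/K+o(1))my$ of the reference capacity unused. This bounds the total length.

In a chain of visitors, all jobs except the first and last have windows in $[a,b]$. By Theorem 3(a) they are strays, so their late intervals are disjoint subsets of $B\cap[a,b]$. A chain of visitors that are not right-far therefore has length at most $2y/K+o(y)$. ∎

Let $[a_1,b_1]$ be the hull of $I_1$ and $y_1$ its length. Let $A_1$ be the total length of its right-far visitors.

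**Case 1: $A_1\le y_1/20$.** By Claim 1, Lemma 8 applies to $I_1$. Schedule first the jobs with $d_j\le a_1'$, then the block, and then the jobs with $r_j\ge b_1'$. By (7), the first part takes time at most $\int_0^{a_1}f(x)+\int_{a_1}^{a_1'}g(x_0)$, and the last part has the symmetric bound. The terms involving $g$ cancel against those in Lemma 8. Hence $\mathrm{OPT}\le\Phi$, a contradiction.

**Case 2: $A_1>y_1/20$.** Put $z=y_1+A_1$, so that $z=\Theta(A_1)$.

*A second cut.* Suppose that $b_1+40Kz\le1$. By the choice of $I_1$, some calm layer $I_2$ meets $[b_1+20Kz,b_1+40Kz]$. Let its hull be $[a_2,b_2]$, with length $y_2$ and at distance $D\le40Kz$ from $[a_1,b_1]$. We have $D+y_2\ge20Kz$, and (C3) gives $y_2\le K(z+D)$. Thus $D\ge2z$ and $y_2=O(z)$. Put $G=[b_1,a_2]$.

If instead $b_1+40Kz>1$, put $G=[b_1,1]$ and $a_2'=1$, and omit everything below that concerns $I_2$. In both situations $|G|=O(z)$.

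*The guests.* Turn the right-far visitors of $I_1$ and the left-far visitors of $I_2$ into guests, with windows $W_j\cap G$. Every job that visits both layers is right-far for $I_1$, and has length at most $z\le|G|/2$. Together with Claim 1, this shows that each new window has length at least $2p_j$. By (C2), the guests have total length
$$A\le A_1+\nu([a_1,a_2])=O(z).$$

The guests can be placed so as to cover measure $\Omega(z)$. To see this, take the right-far visitors of $I_1$ in order of $d_j$. Pack them one after another from $b_1$, skipping any job that would leave its window. Let $Q$ be the packed length. If the last skipped job has $d_j=b_1+t$, then $Q\ge t/2$ by Claim 1. The skipped jobs have total length at most $\nu([a_1,b_1+t])\le2Kt\le4KQ$. Hence $Q\ge A_1/(4K+1)$.

*The schedule.* Remove the guests from the instance, and let $x'$ be the remaining reference load. By Claim 1, Lemma 8 now applies to both layers. The two blocks share no job. We schedule five parts in the following order:

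1. the remaining jobs with $d_j\le a_1'$;
2. the block of $I_1$;
3. the remaining jobs with windows in $[b_1',a_2']$, together with the guests;
4. the block of $I_2$;
5. the remaining jobs with $r_j\ge b_2'$.

The original window of each guest overlaps $G$, so no job precedes a job of an earlier part. Within part 3, shrinking the guests' windows only adds constraints.

Part 3 is a window instance on $[b_1',a_2']$. Contract the times outside $G$ at which its reference load is at most $1$. The resulting horizon has length $\Theta(z)$, so Corollary 1 applies. By Observation 1, for large $m$ part 3 takes time at most
$$\int_{b_1'}^{b_1}g(x_0)+\int_Gf(x')+\int_{a_2}^{a_2'}g(x_0)+\alpha A,$$
where each $x_0$ refers to the corresponding application of Lemma 8.

Bound parts 1 and 5 by (7), and parts 2 and 4 by Lemma 8. Again the terms involving $g$ cancel. Since $f$ has slope $\alpha$ and $\int(x-x')=A$,
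$$\mathrm{OPT}\le\int_0^1f(x')+\alpha A=\int_0^1f(x)=\Phi.$$
This contradiction proves Theorem 2. ∎

### 4.3 Lower Bound

The matching example is classical. Take $m+1$ independent unit jobs. Without preemption two of them share a machine, so $\mathrm{OPT}=2$. With preemption, use $m+1$ slots of length $1/m$ and let a different job rest in each slot. This gives $\mathrm{PRE}=\frac{m+1}{m}$ and completes the proof of Theorem 1. ∎

## 5 Discussion

For large $m$, precedence constraints do not increase the power of preemption. Our proof separates an approximate description of counterexamples from an exact reduction. The reduction needs only one or two well-behaved layers, which is why the errors in the description do not enter the final bound.

Two questions remain. The first is the conjecture for $3\le m<m_0$. Our description of counterexamples relies on two busy machines being negligible compared with $m$, so small cases such as $m=3$ seem to need a different idea. The second is algorithmic. We argue by contradiction, and we do not know whether a given preemptive schedule can be converted in polynomial time into a nonpreemptive one that meets the bound.

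## References

[1] O. Braun and G. Schmidt. Parallel processor scheduling with limited number of preemptions. *SIAM Journal on Computing* 32, 2003.

[2] E. G. Coffman, Jr. and M. R. Garey. Proof of the 4/3 conjecture for preemptive vs. nonpreemptive two-processor scheduling. *Journal of the ACM* 40, 1993.

[3] J. R. Correa, M. Skutella and J. Verschae. The power of preemption on unrelated machines and applications to scheduling orders. *Mathematics of Operations Research* 37, 2012.

[4] R. L. Graham. Bounds for certain multiprocessing anomalies. *Bell System Technical Journal* 45, 1966.

[5] K. S. Hong and J. Y.-T. Leung. Some results on Liu's conjecture. *SIAM Journal on Discrete Mathematics* 5, 1992.

[6] K. Jansen and F. Ohnesorge. The approximation threshold for moldable precedence scheduling. arXiv:2612.48269.

[7] C. L. Liu. Optimal scheduling on multi-processor computing systems. *13th Annual Symposium on Switching and Automata Theory*, 155–160, 1972.

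[8] N. Megow and B. Zondervan. The power of migration on identical machines is two. arXiv:2611.12034.

[9] C. Phillips, C. Stein and J. Wein. Minimizing average completion time in the presence of release dates. *Mathematical Programming* 82, 1998.

[10] A. J. Soper and V. A. Strusevich. Power of preemption on uniform parallel machines. *APPROX/RANDOM*, 2014.
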